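# High-Accuracy Min-Cost Bipartite Matching with Penalties in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study minimum-cost bipartite matching, with or without penalties, for $n$ points in $\mathbb R^d$ when a pair $(r,b)$ costs $\|r-b\|^q$. The known near-linear time approximation schemes pay a polynomial factor in $1/\varepsilon$, so they are no longer subquadratic when the error must be polynomially small. We show that for the Euclidean cost in $\mathbb R^3$, a $(1+\varepsilon)$-approximate solution can be computed deterministically in $O(n^{1+\gamma}\varepsilon^{-\gamma})$ time for every constant $\gamma>0$. The same bound holds for $q=2$ in $\mathbb R^3$ and for every exponent in the plane. In every other dimension and for every other exponent, we show that polynomial accuracy is at least as hard as Hopcroft's point-line incidence problem, even without penalties.

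## 1 Introduction

The cheapest one-to-one correspondence between two point sets is a standard way to compare them. It gives the earth mover's distance when a pair costs its length, and the $q$-Wasserstein distance when a pair costs the $q$th power of its length. For the earth mover's distance in fixed dimension, a $(1+\varepsilon)$-approximation can be computed in $n\,\mathrm{poly}(\log n,1/\varepsilon)$ time [1, 13, 21]. Recently, Oh, Park, and Song [19] obtained such a bound in doubling metrics for a model in which any point may stay unmatched at a price.

These algorithms are fast only at low accuracy. With $\varepsilon=1/n$, their bounds are no better than the $n^{2+o(1)}$ time of a general minimum-cost flow algorithm [4, 8]. For high accuracy, Sharathkumar and Agarwal [24] gave an algorithm that uses $O(n^{3/2}\log(n/\varepsilon))$ operations of a dynamic weighted nearest neighbor structure. In $\mathbb R^3$, the known structures take $n^{\Omega(1)}$ time per operation. It is therefore natural to ask in which geometric settings almost-linear time and high accuracy can be achieved together.

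We consider this question in the penalty model. Fix a dimension $d$ and a rational exponent $q>0$. The input consists of a set $R$ of red points and a set $B$ of blue points in $\mathbb R^d$, with $|R|+|B|=n$, and a *penalty function* $p\colon R\cup B\to\mathbb R_{\ge0}$. Several points may share a location. The *cost* of a matching $M\subseteq R\times B$ is
$$\mathrm w(M)=\sum_{(r,b)\in M}\|r-b\|^q+\sum_{v\in U(M)}p(v),$$
where $U(M)$ is the set of unmatched points. Let $\mathsf{OPT}$ be the minimum cost. Perfect matching is the special case of very large penalties, and many-to-many matching also reduces to this problem [19].

**Our results.** We call $(d,q)$ *admissible* if $d\le2$, or if $d=3$ and $q\in\{1,2\}$. The main case is $d=3$, $q=1$.

**Theorem 1.** *Let $(d,q)$ be admissible and let $\gamma>0$ be a constant. There is a deterministic algorithm that, given $0<\varepsilon\le1$, computes a $(1+\varepsilon)$-approximate minimum-cost bipartite matching with penalties in $O(n^{1+\gamma}\varepsilon^{-\gamma})$ time.*

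For example, the earth mover's distance in $\mathbb R^3$ can be computed with relative error $n^{-100}$ in $O(n^{1.01})$ time.

In *Hopcroft's problem*, we are given $n$ points and $n$ lines in the plane and must decide whether some point lies on some line. We consider integer inputs bounded by a polynomial in $n$. The problem can be solved in $O(n^{4/3})$ time [7], and no smaller exponent is known to us. The exponent $4/3$ is optimal for a natural class of algorithms [11].

**Theorem 2.** *Suppose that $(d,q)$ is not admissible. Then Hopcroft's problem reduces in $O(n)$ time to computing a $(1+n^{-O(1)})$-approximate minimum-cost perfect bipartite matching of $O(n)$ points in $\mathbb R^d$.*

Thus Theorem 1 holds for exactly the admissible pairs, unless Hopcroft's problem can be solved in $O(n^{1+\gamma})$ time for every $\gamma>0$.

Theorem 1 has two limitations. The dependence on $1/\varepsilon$ is an arbitrarily small power, and we do not prove a polylogarithmic bound. Also, for each $\gamma$ the algorithm uses constants whose existence follows from a compactness argument, and we give no explicit bound on them.

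**Additional related work.** Exact algorithms in the plane go back to Vaidya [25] and to Agarwal, Efrat, and Sharir [2]. For planar points with bounded integer coordinates, roughly $n^{3/2}$ time suffices for perfect matching [23] and for many-to-many matching [20]. Lahn and Raghvendra [17] studied approximation for $q=2$ in the plane. Rohatgi [22] proved conditional lower bounds when the dimension grows with $n$.

Several ingredients of our algorithm are known. Its outer loop is a form of cost scaling [14], and a related reduction from exact to approximate flow appears in [15]. Compressing a matching instance by bicliques is due to Feder and Motwani [12], and Cabello et al. [5] combined geometric biclique covers with fast flow algorithms. Our main contribution is the proof that the relevant matrices have approximate biclique covers of almost linear size. The closest earlier work we know of concerns incidences between points and hyperplanes that have all the points on one side [9], where the bounds have exponent $4/3$.

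**Terminology.** A vector $y\in\mathbb R^{R\cup B}$ is *feasible* if $y_v\le p(v)$ for every point $v$ and the *slack*
$$s(r,b)=\|r-b\|^q-y_r-y_b$$
is nonnegative for every pair. We write $\Sigma y$ for the sum of the entries of $y$. By linear programming duality, $\mathsf{OPT}$ is the maximum of $\Sigma y$ over all feasible vectors.

A *block* of a matrix is a product $I\times I'$ of a set of rows and a set of columns. Its *size* is $|I|+|I'|$. A *$(t,K)$-cover* is a family of blocks that contains every entry of value at most $t$ and no entry of value greater than $Kt$. A *$\rho$-clustering* is a finite family of blocks with pairwise disjoint row sets and pairwise disjoint column sets, all of whose entries are at most $\rho$. Its *mass* under a probability distribution on the entries is the probability of the union of its blocks.

## 2 Main Obstacles and Our Approach

**Scaling with approximate slacks.** Suppose that we have a feasible vector $y$ and know every slack up to a constant factor. Solving the matching problem on the approximate slacks closes a constant fraction of the duality gap. After logarithmically many rounds, the gap is polynomially small. Each round is a small flow problem if the slack matrix has small $(t,O(1))$-covers. The whole difficulty is to find such covers.

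**Why the direct approach is insufficient.** The slack of a pair can be tiny compared with its length. Two very close points can therefore have quite different slacks, and a quadtree or split-tree does not give a cover. Range searching gives covers, but with a polynomial overhead.

For $q=1$ and $d=3$, the slack is locally comparable to a nonnegative matrix of rank six. This fact is not enough either. The matrix $(aa'-u-u')^2$, whose rows are points $(a,u)$ and whose columns are lines with parameters $(a',u')$, is nonnegative and has rank six. Its zeros are the point-line incidences, so covering them is as hard as Hopcroft's problem (compare [10]).

**Our approach.** We use an additional property of the Euclidean cost. Its row and column vectors lie on two quadrics whose matrices are inverse to each other. This is the classical representation of spheres in Lie sphere geometry [6].

We first reduce the covering problem to the existence of a clustering of fairly large mass under any given distribution on the small entries. If such clusterings did not always exist, we could pass to a limit and obtain a measure on the zeros of a nonnegative bilinear form. In this limit, the neighbors of every vertex form a set of positive dimension.

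We then zoom in on a typical red vertex. Nonnegativity forces the nearby red vertices to lie close to a subspace, and the quadric confines them further to a line or a conic. On such a curve, the neighborhoods of different blue vertices interlace. This makes the configuration rigid and yields a single block of zeros with positive mass, a contradiction.

The existence statement is enough for an algorithm. At any fixed precision, a matrix of constant rank has only constantly many different rows and columns, so each refinement step can be found by exhaustive search.

## 3 Main Algorithm

In this section, we prove Theorem 1 from two lemmas whose proofs are deferred.

**Reduction to bounded spread.** An instance is *$N$-bounded* if $N\ge n$, all coordinates and penalties are in $\{0,\dots,N\}$, and no red point coincides with a blue point. The following lemma is proved in Section 6. It is the only step that uses arithmetic on real numbers. All later numbers have $O(\log N)$ bits.

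**Lemma 3.** *Let $(d,q)$ be admissible and let $K'$ be a constant. In $O(n\log^2n)$ time, we can either solve the instance exactly or construct an $N$-bounded instance in which every matching with additive error at most $K'n$ is a $(1+\varepsilon)$-approximation for the original instance. Here $N=O((n/\varepsilon)^c)$, where $c$ depends only on $q$.*

### 3.1 Block Network

The next lemma is the main technical result. It is proved in Sections 4 and 5.

**Lemma 4 (Cover Lemma).** *For every admissible $(d,q)$ and every $\gamma>0$, there is a constant $K\ge1$ with the following property. Given an $N$-bounded instance, a feasible integer vector $y$ with $\|y\|_\infty\le N^2$, and an integer $t\ge1$, we can compute a $(t,K)$-cover of the slack matrix in $O(nN^\gamma)$ time.*

Given $y$, we compute a cover for each $t=1,2,4,\dots$ until $t$ exceeds all slacks. Each block in the cover for $t$ receives the *price* $\lfloor t/2\rfloor$. Let $\tilde s(r,b)$ be the smallest price of a block that contains $(r,b)$. By the two properties of a cover,
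$$\tilde s(r,b)\le s(r,b)\le2K\bigl(\tilde s(r,b)+1\bigr).\tag{1}$$
The *auxiliary instance* has pair costs $\tilde s$ and penalties $\tilde p(v)=p(v)-y_v$. Let $\tilde{\mathrm w}$ be its cost function.

We solve it using the *block network*, which has a node for each point, a node for each block, and a hub. For a block $I\times I'$, every point of $I$ has an arc to the block node whose cost is the price. The block node has a zero-cost arc to every point of $I'$. Every red point $r$ has an arc of cost $\tilde p(r)$ to the hub, and the hub has an arc of cost $\tilde p(b)$ to every blue point $b$. Red points supply one unit, blue points demand one unit, and the hub has supply $|B|-|R|$. The arcs are uncapacitated.

We use the following result of van den Brand et al. [4]. An optimal integral flow in a network with $m$ arcs and integer data bounded by $W$ can be computed deterministically in $m^{1+o(1)}\log^{O(1)}W$ time. Pairing the incoming and outgoing units at each block node gives an optimal matching $\tilde M$ of the auxiliary instance.

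We also need optimal node potentials $\pi$. They are the distances from an added source in the residual network. We obtain them by a second flow computation that sends one unit from this source to every node, since all arcs used by that flow lie on shortest paths. Normalize $\pi$ to be zero at the hub, and set $z_r=-\pi(r)$ and $z_b=\pi(b)$. Then $z$ is integral and feasible for the auxiliary instance, and $\Sigma z=\tilde{\mathrm w}(\tilde M)$.

### 3.2 Algorithm

Apply Lemma 3 with $K'=4K$, and start with $y=0$. In each round, compute $\tilde M$ and $z$ as above. If $\Sigma z\le n$, return $\tilde M$. Otherwise, replace $y$ by $y+z$ and continue.

### 3.3 Analysis

*Proof of Theorem 1.* By (1), the vector $y+z$ is feasible. Since $\Sigma y\ge0$ and $y_v\le N$ throughout, we always have $\|y\|_\infty\le N^2$.

For every matching $M$, the value $\mathrm w(M)-\Sigma y$ is the sum of the slacks of its pairs and of $\tilde p(v)$ over its unmatched points. Hence (1) gives
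$$\mathsf{OPT}-\Sigma y\le\mathrm w(\tilde M)-\Sigma y\le2K(\Sigma z+n).$$
If the algorithm stops, then $\mathrm w(\tilde M)\le\Sigma y+4Kn\le\mathsf{OPT}+4Kn$, as Lemma 3 requires. If it continues, then $\Sigma z\ge(\mathsf{OPT}-\Sigma y)/(4K)$, so the gap shrinks by the factor $1-1/(4K)$. Since $\Sigma z$ never exceeds the gap, there are $O(\log N)$ rounds.

Each round takes $(nN^\gamma)^{1+o(1)}\log^{O(1)}N$ time. The theorem follows after replacing $\gamma$ by a sufficiently small constant multiple of itself. ∎

The same proof handles positive integer masses of total $W$ in $O(n^{1+\gamma}(W/\varepsilon)^\gamma)$ time. The masses become supplies and demands, and $W$ replaces $n$ in the error bounds.

## 4 Analysis of Slack Matrices

A *Lie form* is a symmetric $6\times6$ matrix with two eigenvalues of one sign and four of the other. Its inverse is also a Lie form, and its quadratic form does not vanish identically on any three-dimensional subspace.

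Fix an integer $k\ge2$. A finite real matrix $S$ is a *$k$-model* if it has one of the following types.

- **(L)** The rank of $S$ is at most five.
- **(Q)** $S(r,b)=X_r^{\mathsf T}GX'_b$ for a Lie form $G$ and vectors satisfying $X_r^{\mathsf T}GX_r=X_b'^{\mathsf T}GX'_b=0$.
- **(T)** $S(r,b)=P_r(\beta_b)+Q_b(\alpha_r)$ for real numbers $\alpha_r,\beta_b$ and polynomials $P_r,Q_b$ of degree less than $k$.

Each type is closed under scaling and under taking submatrices. The goal of this section is the following lemma.

**Lemma 5 (Clustering Lemma).** *For every $k\ge2$ and $\gamma>0$, there is $\tau\in(0,1/2)$ with the following property. Let $S$ have entries in $[0,\Delta]$ and be entrywise within $\tau\Delta$ of a $k$-model. Let $\mu$ be a probability distribution on the entries of value at most $\tau\Delta$. Then for some $\rho\in[\tau,1/2]$, the matrix $S$ has a $\rho\Delta$-clustering of mass at least $\rho^\gamma$.*

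### 4.1 Contact Measures

Let $V=\mathbb R^D$, and let $\mu$ be a compactly supported Borel probability measure on pairs $(X,Y)\in V\times V$. Let $\mathcal X$ and $\mathcal Y$ be the two projections of its support. We call their elements *red* and *blue* vertices. We say that $\mu$ is a *contact measure* if
$$\langle X,Y\rangle\ge0\ \text{ on }\mathcal X\times\mathcal Y\qquad\text{and}\qquad\langle X,Y\rangle=0\ \ \mu\text{-almost surely}.$$
The *fiber* $\mu_X$ is the conditional law of $Y$ given $X$, and $\mu_Y$ is defined symmetrically. Fractions of the neighbors of a vertex are measured in its fiber. We discard null sets without comment.

Clusterings of the matrix $\langle X,Y\rangle$ on $\mathcal X\times\mathcal Y$ are defined as before, using Borel sets. We call $\mu$ *tame* if, for every $\gamma>0$, there are arbitrarily small $\rho$ for which some $\rho$-clustering has mass at least $\rho^\gamma$. Otherwise $\mu$ is *wild*. Constant factors in the mass or in $\rho$ do not affect this definition. Therefore the following operations preserve wildness:

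- passing to a *restriction*, meaning a probability measure with bounded density with respect to $\mu$;
- mapping red and blue vertices to new vectors in a way that changes $\langle X,Y\rangle$ by at most a constant factor.

In both cases, a clustering of the new measure pulls back to a clustering of $\mu$.

**Lemma 6.** *If $\mu$ is wild, there is $\gamma_0>0$ such that the following holds for almost every $Y$. For all sufficiently large $j$, every dyadic cube of side $2^{-j}$ has $\mu_Y$-mass at most $2^{-\gamma_0j}$. The same is true for the fibers $\mu_X$.*

*Proof.* Assign each $Y$ to a dyadic cube of side $2^{-j}$ with the largest $\mu_Y$-mass, and denote this mass by $f_j(Y)$. The cube contains a point orthogonal to $Y$. Pairing each cube with the blue vertices assigned to it therefore gives an $O(2^{-j})$-clustering of mass $\mathbb E f_j$. Since $\mu$ is wild, there is $\gamma_0>0$ such that $\mathbb Ef_j\le2^{-2\gamma_0j}$ for all large $j$. Markov's inequality and the Borel–Cantelli lemma finish the proof. ∎

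We call $\mu$ *regular* if the following two conditions hold.

1. There are linear functionals $\ell,\ell'$ with $\ell=1$ on $\mathcal X$ and $\ell'=1$ on $\mathcal Y$.
2. There is an integer $e$ such that almost every fiber $\mu_X$ is carried by an $e$-dimensional subspace $E_X$ and gives zero mass to every proper subspace of $E_X$.

**Lemma 7.** *Every wild measure can be made regular by restricting it and multiplying its vertices by positive scalars. If condition 1 already holds, restriction suffices. Every regular wild measure has $3\le e\le D-1$.*

*Proof.* By Lemma 6 the fibers have no atoms, so $X$ and $Y$ are nonzero almost surely. Restricting to a small neighborhood of a nonzero pair in the support and rescaling gives condition 1.

Let $e$ be the least integer such that, for some restriction, almost every $\mu_X$ is carried by a subspace of dimension at most $e$. Pass to this restriction. Suppose that, with positive probability, $\mu_X$ gives positive mass to a subspace of dimension less than $e$. Then $e$ independent samples from $\mu_X$ are linearly dependent with positive probability. By symmetry, $Y\in\operatorname{span}(Y_1,\dots,Y_{e-1})$ with positive probability, where $Y,Y_1,\dots,Y_{e-1}$ are independent samples from $\mu_X$.

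Write $Y_j=g(X,u_j)$, where $g$ is Borel and the $u_j$ are uniform in $[0,1]$ and independent of $(X,Y)$. By Fubini's theorem, we can fix the $u_j$ so that the event still has positive probability. Restricting to this event contradicts the choice of $e$. This proves condition 2.

We have $e\le D-1$ because $E_X\subseteq X^\perp$, and $e\ge2$ because there are no atoms. Suppose that $e=2$. The convex hull of the support of $\mu_X$ is then a segment. The mean $\bar Y_X$ of $\mu_X$ and almost every neighbor $Y$ of $X$ lie in its relative interior. Every red vertex is nonnegative on this segment, so it is orthogonal to $Y$ if and only if it is orthogonal to $\bar Y_X$.

Put $W(Z)=\operatorname{span}(\mathcal X\cap Z^\perp)$. Almost surely, $W(\bar Y_X)=W(Y)$. Moreover, $X\in W(\bar Y_X)$ and $Y\perp W(Y)$. Partition the subspaces of $V$ into finitely many cells within which the orthogonal projections differ by at most $\rho$. Label $X$ by the cell of $W(\bar Y_X)$, and label $Y$ by the cell of $W(Y)$. Equal labels define an $O(\rho)$-clustering of mass one, contradicting wildness. ∎

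The next lemma finds a scale at which many blue fibers are spread out. It is essential that $t$ and $m$ do not depend on the set $A$.

**Lemma 8.** *Let $\mu$ be wild and let $\omega>0$. There are an integer $t$ and a number $m>0$ such that every set $A$ of red vertices with positive measure has the following property. For arbitrarily large $j$, there are a dyadic cube $C$ of side $2^{-j}$ and an event $F\subseteq(A\cap C)\times V$ with $\mu(F\mid X\in A\cap C)\ge m$, such that every fiber of a blue vertex in $\mu(\cdot\mid F)$ gives mass at most $\omega$ to each dyadic cube of side $2^{-j-t}$.*

*Proof.* Work under $\mu(\cdot\mid X\in A)$. Let $C_j(X)$ be the dyadic cube of side $2^{-j}$ that contains $X$, and let $h_j=-\log_2\mu_Y(C_j(X)\mid A)$. Each $\mathbb Eh_j$ is finite. By Lemma 6 and Fatou's lemma, $\liminf\mathbb Eh_j/j\ge\gamma_0$. Hence, for every $t$, there are infinitely many $j$ for which $Z=h_{j+t}-h_j$ has mean at least $\gamma_0t/2$.

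A cube has $2^{Dt}$ subcubes $t$ levels below it, so $\Pr[Z>Dt+u]\le2^{-u}$. It follows that
$$\gamma_0t/2\le\gamma_0t/4+Dt\Pr[Z\ge\gamma_0t/4]+2.$$
For $t\ge16/\gamma_0$, the event $Z\ge\gamma_0t/4$ thus has probability at least $2m$, where $m=\gamma_0/(16D)$.

Choose a cube $C$ in which its conditional probability is at least $2m$. Obtain $F$ from this event by discarding every $Y$ for which its probability, given $Y$ and $X\in A\cap C$, is less than $m$. At least mass $m$ remains. In each remaining fiber, a subcube has mass at most $2^{-\gamma_0t/4}/m$. This is at most $\omega$ for large $t$. ∎

### 4.2 Rigidity

The following lemma is the interlacing argument. Its constants must be chosen in the stated order.

**Lemma 9 (Rigidity Lemma).** *Let $k,l\ge2$, $J=100l$, $0<c,w<1$, and $C_0\ge1$. There is $\theta>0$ such that the following holds for all $z_1,\dots,z_J\in\mathbb R^l$ any $l$ of which are linearly independent, and for all sufficiently small $\delta>0$.*

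*Let $\mu$ be a contact measure with linear coordinates $X=(P,\xi)$ and $Y=(\eta,Q)$ in $\mathbb R^l\times\mathbb R^k$, such that $\langle X,Y\rangle=P\cdot\eta+\xi\cdot Q$. Assume the following.*

- *(a) $\|\xi\|\le C_0$. The red vertices are divided into finitely many classes, within each of which $\xi$ varies by at most $c/10$. Every $\mu_Y$ gives mass at least $w$ to every red class.*
- *(b) For every $Y$ and every unit vector $v$, we have $\mu_Y(|\xi\cdot v|<c)\le1/10$.*
- *(c) Every blue vertex has $\|\eta-z_j\|\le\delta$ for some $j$, called its class. Outside a set of measure $\theta$, every red vertex is balanced, meaning that its fiber gives mass between $1/(2J)$ and $2/J$ to every blue class.*

*Then $\mu$ is tame.*

*Proof.* For an $l\times k$ matrix $H$, the *gauge change*
$$P\mapsto P+H\xi,\qquad Q\mapsto Q-H^{\mathsf T}\eta$$
preserves $\langle X,Y\rangle$. The *size* of a vertex in a given gauge is $\|P\|$ or $\|Q\|$. A *frame of size $\sigma$* consists of a gauge and one vertex of size at most $\sigma$ from each red class and each blue class. Some frame exists. We show that a frame of size $\sigma>0$ yields a frame of size $\sigma/2$. Below, the hidden constants do not depend on $\delta$ or $\sigma$.

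*Step 1: in the gauge of the frame, all vertices outside a set of total measure $3\theta$ have size $O(\sigma)$.*

Let $C_1$ bound $\|\xi\|$ and $\|\eta\|$, and put $T=10C_1\sigma/c$. Consider a blue vertex $Y$ of size $L\ge T$ and a neighbor $X$. Let $X^*$ and $Y^*$ be the frame vertices in their classes. From $\langle X^*,Y\rangle\ge0$ and (a), we get
$$\xi\cdot Q\ge-C_1\sigma-cL/10>-cL.$$
By (b), at least $9/10$ of the neighbors therefore satisfy $\xi\cdot Q\ge cL$, that is, $P\cdot\eta\le-cL$. On the other hand, $\langle X,Y^*\rangle\ge0$ gives $P\cdot\eta^*\ge-cL/10$. Since $\|\eta-\eta^*\|\le2\delta$, these neighbors have $\|P\|\ge cL/(4\delta)$.

By the independence of the $z_j$, there is $c_1>0$ such that every $P$ satisfies $|P\cdot z_j|\ge2c_1\|P\|$ for all but at most $l-1$ indices $j$. Take $\delta\le c_1$. Then at least $9/10$ of the neighbors of a balanced red vertex satisfy
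$$C_1\|Q\|\ge|\xi\cdot Q|=|P\cdot\eta|\ge c_1\|P\|.$$

Define the *height* of a red vertex as $c_1\|P\|/(2C_1)$, and that of a blue vertex as $\|Q\|$. Call a vertex *high* if its height is at least $T$. For small $\delta$, we have shown that every high blue vertex and every high balanced red vertex is strictly lower than $9/10$ of its neighbors.

Let $x$ and $x'$ be the measures of the high red and high blue vertices. Count the edges between high vertices at their lower endpoints. This gives
$$0.9(x-\theta)+0.9x'\le\min(x,x')\le(x+x')/2,$$
so $x+x'\le3\theta$.

*Step 2: there is a frame of size $O(\delta\sigma)$.*

A vertex is *$0$-good* if it is not high and, when red, is balanced. It is *$(i+1)$-good* if it is $i$-good and its fiber gives positive mass to the $i$-good vertices of every class of the other color. The vertices that are not $0$-good have total measure at most $4\theta$. By (a) and (c), this exceptional measure grows by a factor of at most $1+1/w+2J$ in each step. Every class has measure at least $\min(w,1/(4J))$. We fix $\theta$, depending only on $w$ and $J$, so that every class contains a $3$-good vertex.

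Let $Y,Y'$ be $1$-good blue vertices of the same class, and put $v=Q'-Q$. In each red class, $Y$ has a neighbor $X$ of size $O(\sigma)$, and
$$0\le\langle X,Y'\rangle-\langle X,Y\rangle=P\cdot(\eta'-\eta)+\xi\cdot v.$$
Thus $\xi\cdot v\ge-O(\delta\sigma)$ at one vertex of the class. Exchanging $Y$ and $Y'$ gives $\xi\cdot v\le O(\delta\sigma)$ at another vertex of the class. By (a), every red vertex satisfies $|\xi\cdot v|\le O(\delta\sigma)+c\|v\|/10$. By (b), we conclude that $\|Q'-Q\|=O(\delta\sigma)$.

Choose $1$-good blue vertices $(\eta^j,Q^j)$ in the classes $j=1,\dots,l$. Apply the gauge change determined by $H^{\mathsf T}\eta^j=Q^j$. It has $\|H\|=O(\sigma)$. In the new gauge, we obtain three bounds in turn.

- Every $1$-good blue vertex in the classes $1,\dots,l$ has size $O(\delta\sigma)$, by the preceding paragraph.
- Every $2$-good red vertex has such a neighbor in each of these classes. Hence $|P\cdot\eta|=O(\delta\sigma)$ at $l$ points close to $z_1,\dots,z_l$, and $\|P\|=O(\delta\sigma)$.
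- Every $3$-good blue vertex has a $2$-good neighbor in each red class. Hence $|\xi\cdot Q|=O(\delta\sigma)$ at one vertex of each class, and (a) and (b) give $\|Q\|=O(\delta\sigma)$.

This gives a frame of size $O(\delta\sigma)$, which is at most $\sigma/2$ for small $\delta$.

Consequently, there are frames of arbitrarily small size $\sigma$. By Step 1, each of them gives a single block with entries $O(\sigma)$ and mass at least $1-3\theta$. Hence $\mu$ is tame. ∎

### 4.3 Zooming in on a Red Vertex

Let $\mu$ be regular. Consider the map $X\mapsto(X,\mu_X)$, where measures carry a metric for weak convergence. Call $X_0$ *typical* if its fiber satisfies condition 2 and its image lies in the support of the image measure. Almost every red vertex is typical.

For a typical $X_0$, let $A_i$ be the set of red vertices whose image is within distance $1/i$ of the image of $X_0$. Each $A_i$ has positive measure. Write $E_0=E_{X_0}$, and let $\Pi_X$ be the orthogonal projection onto $E_X$. The asymptotic notation below refers to $i\to\infty$ and is uniform over the vertices involved.

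**Lemma 10.** *For $X,X'\in A_i$, we have $E_X\to E_0$ and $\|\Pi_X(X'-X)\|=o(\|X'-X\|)$.*

*Proof.* The second moment matrix of $\mu_X$ has range $E_X$ and rank $e$, and it converges to that of $\mu_{X_0}$. So $E_X\to E_0$, and the least nonzero eigenvalue stays bounded away from zero.

The function $f(Y)=\langle X',Y\rangle$ is nonnegative and $O(\|\Pi_XX'\|)$ on the support of $\mu_X$. Therefore
$$\|\Pi_XX'\|^2=O\Bigl(\int f^2\,d\mu_X\Bigr)=O\bigl(\|\Pi_XX'\|\,\langle X',\bar Y_X\rangle\bigr).$$
Moreover,
$$\langle X',\bar Y_X\rangle\le\langle X',\bar Y_X\rangle+\langle X,\bar Y_{X'}\rangle=\langle X'-X,\bar Y_X-\bar Y_{X'}\rangle=o(\|X'-X\|).$$
Since $\Pi_XX=0$, the lemma follows. ∎

Write $\mathsf m_k(a)=(1,a,\dots,a^{k-1})$. We call a typical $X_0$ a *curve point* if the following holds for every sequence of dyadic cubes $C_i$ that meet $A_i$ and have side $\rho_i\to0$. There are an integer $k$ with $2\le k\le D-2$, surjective linear maps $\xi_i\colon V\to\mathbb R^k$, and uniformly bounded real functions $a_i$ on $A_i\cap C_i$ such that:

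- (C1) the kernels $U_i$ of the $\xi_i$ converge to a subspace $U$ with $U\cap E_0^\perp=\{0\}$;
- (C2) $\xi_i(X)=\mathsf m_k(a_i(X))+o(1)$ on $A_i\cap C_i$;
- (C3) $\|X-X'\|=O(\rho_i|a_i(X)-a_i(X')|)+o(\rho_i)$ on $A_i\cap C_i$.

**Lemma 11.** *A regular wild measure has no curve point.*

*Proof.* Suppose that $X_0$ is a curve point. We construct a restriction that satisfies the hypotheses of Lemma 9.

*Conditions (a) and (b).* Apply Lemma 8 with $\omega=1/(100D2^D)$ to each $A_i$. We obtain cubes $C_i$ of side $\rho_i\to0$ and events $F_i$, with $t$ and $m$ independent of $i$. Take $\xi_i$ and $a_i$ as in the definition of a curve point.

For a unit vector $v$, consider the set of all $a$ in a fixed bounded interval with $|v\cdot\mathsf m_k(a)|\le2c$. It consists of at most $k$ intervals. Their lengths tend to zero with $c$, uniformly in $v$, by compactness of the unit sphere. By (C2) and (C3), we can fix $c>0$ such that, for all large $i$ and all unit $v$, the set
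$$\{X\in A_i\cap C_i:|\xi_i(X)\cdot v|<c\}$$
is a union of $k$ sets of diameter less than $2^{-t}\rho_i$. It meets at most $k2^D$ dyadic cubes of side $2^{-t}\rho_i$. So it has mass at most $1/100$ in the fiber of every blue vertex in $\mu(\cdot\mid F_i)$.

Divide a fixed ball containing the values of the $\xi_i$ into $M$ cells of diameter at most $c/10$. From the fiber of each blue vertex, delete the cells of mass less than $w=1/(100M)$. Then keep only the blue vertices whose set of remaining cells is the most common one, by mass. Call the resulting event $F'_i$. With the remaining cells as red classes, $\mu(\cdot\mid F'_i)$ satisfies (a) and (b). Also, $\mu(F'_i\mid X\in A_i\cap C_i)\ge m_0:=2^{-M-1}m$. None of these constants depends on $i$. Put $l=D-k$, and let $\theta$ be given by Lemma 9.

*Coordinates.* Write $X=P+L_i\xi_i(X)$, where $L_i$ is a right inverse of $\xi_i$ and $P\in U_i$. Let $\eta$ be the orthogonal projection of $Y$ onto $U_i$, and let $Q=L_i^{\mathsf T}Y$. Then $\langle X,Y\rangle=P\cdot\eta+\xi_i(X)\cdot Q$. Identify $U_i$ with $U\cong\mathbb R^l$ by isometries that converge to the identity.

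Let $\nu$ be the projection of $\mu_{X_0}$ onto $U$. By (C1), a nonzero vector of $U$ is orthogonal only to a proper subspace of $E_0$. By regularity, $\nu$ gives zero mass to every proper subspace of $U$.

*Condition (c).* Draw $X$ from $\mu(\cdot\mid X\in A_i\cap C_i)$. Let $\lambda_i$ be the image under $\eta$ of the part of $\mu_X$ that lies in $F'_i$, without normalization. This is a random measure of mass at most one on a fixed compact set. Pass to a subsequence along which it converges in law to a random measure $\lambda$. The images of the full fibers converge weakly to $\nu$, uniformly over $A_i$. Hence $\lambda\le\nu$ almost surely. Also, the expected mass of $\lambda$ is at least $m_0$.

Let $\mathsf B(z,\delta)$ denote a ball in $U$. By the Lebesgue–Besicovitch differentiation theorem and Fubini's theorem, for $\nu$-almost every $z$, the random variable
$$\lambda(\mathsf B(z,\delta))/\nu(\mathsf B(z,\delta))\in[0,1]$$
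converges almost surely, and hence in $L^1$, to a random variable $g_z$ as $\delta\to0$. We have $\int\|g_z\|_1\,d\nu\ge m_0$.

Put $\theta'=\theta/(40J)$. Since $L^1$ is separable, there is $g\ne0$ such that $\|g_z-g\|_1\le\theta'\|g\|_1$ for a set of points $z$ that is not $\nu$-null. This set is not contained in finitely many proper subspaces. So it contains points $z_1,\dots,z_J$ any $l$ of which are independent.

Now choose $\delta$ small enough for Lemma 9. We also require that the balls $\mathsf B_j=\mathsf B(z_j,\delta)$ are disjoint, have $\nu$-null boundaries, and satisfy $\|\lambda(\mathsf B_j)/\nu(\mathsf B_j)-g\|_1\le2\theta'\|g\|_1$. Finally choose $i$ large. By convergence in law, the variables $w_j=\lambda_i(\mathsf B_j)/\nu(\mathsf B_j)$ satisfy
$$\mathbb E|w_j-w_1|\le5\theta'\|g\|_1\qquad\text{and}\qquad\mathbb Ew_j\ge\|g\|_1/2.$$

Let $\mu'$ be the restriction of $\mu$ whose density is proportional to $1/\nu(\mathsf B_j)$ on $F'_i\cap\{\eta\in\mathsf B_j\}$ for each $j$, and is zero elsewhere. The new weights depend only on $Y$, so (a) and (b) still hold. The fiber of a red vertex gives mass $w_j/\sum_{j'}w_{j'}$ to blue class $j$. Let $\bar w$ be the average of the $w_j$. Under $\mu'$, the expected $\ell_1$-distance of these masses from the uniform distribution is
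$$\frac{\mathbb E\sum_j|w_j-\bar w|}{\mathbb E\sum_jw_j}\le20\theta'.$$
By Markov's inequality, the unbalanced red vertices have measure at most $40J\theta'=\theta$.

By Lemma 9, $\mu'$ is tame. This is a contradiction, since $\mu'$ is a restriction of a wild measure. ∎

### 4.4 The Three Models

**Lemma 12.** *A contact measure is tame in each of the following cases.*

- *(L′) $D\le5$.*
- *(Q′) $D=6$, and $X^{\mathsf T}GX=Y^{\mathsf T}G^{-1}Y=0$ on the support for some Lie form $G$.*
- *(T′) $V=\mathbb R^k\times\mathbb R^k$ with $k\ge2$, and the vertices have the form $X=(P,\mathsf m_k(\alpha))$ and $Y=(\mathsf m_k(\beta),Q)$.*

*Proof.* Suppose that the measure is wild. By Lemma 7, we may assume that it is regular. In case (T′) no rescaling is needed, so each case is preserved. We begin with a sufficient condition for a curve point.

*Claim.* Let $X_0$ be typical, and let $2\le k'\le D-2$. Suppose that a surjective linear map $\xi\colon V\to\mathbb R^{k'}$ satisfies $\xi(X)=\mathsf m_{k'}(\alpha(X))$ on $\mathcal X$ and $\ker\xi\cap E_0^\perp=\{0\}$. Then $X_0$ is a curve point.

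Indeed, for large $i$ and $X\in A_i$, every $Z\in V$ satisfies $\|Z\|=O(\|\xi Z\|+\|\Pi_XZ\|)$. Lemma 10 then gives $\|X-X'\|=O(|\alpha(X)-\alpha(X')|)$ on $A_i$. Pick $X_i\in A_i\cap C_i$ and put $a_i=(\alpha-\alpha(X_i))/\rho_i$. This function is bounded because $\alpha$ is linear. Moreover, $\mathsf m_{k'}(a_i)$ is an invertible linear function of $\mathsf m_{k'}(\alpha)$, which defines $\xi_i$. Conditions (C1)–(C3) follow.

*The case $e\ge D-2$.* Since $e\ge3$, this includes (L′). The space $E_0^\perp$ has dimension at most two and contains $X_0$, where $\ell=1$. So there is a linear functional $\alpha$ such that $\xi=(\ell,\alpha)$ is surjective on $V$ and injective on $E_0^\perp$. Since $D\ge e+1\ge4$, the claim applies with $k'=2$, contradicting Lemma 11.

*The case (Q′) with $e=3$.* We first show that the form $G^{-1}$ is nondegenerate on $E_X$. It is not identically zero there, because it is a Lie form. If it had rank one or two on $E_X$, its zeros in $E_X$ would lie in at most two proper subspaces. This would contradict regularity.

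Write $[Z,Z']=Z^{\mathsf T}GZ'$. This form is then nondegenerate on $G^{-1}E_X$, whose orthogonal complement with respect to the form is $E_X^\perp$. Thus $V=G^{-1}E_X\oplus E_X^\perp$, and the form is also nondegenerate on $E_X^\perp$.

Let $X_0$ be typical, and let cubes $C_i$ be given. Pick $X_i\in A_i\cap C_i$, and put $U_i=G^{-1}E_{X_i}$ and $W_i=E_{X_i}^\perp$. The spaces $U_i$ converge to $G^{-1}E_0$, which gives (C1).

The vector $X_i\in W_i$ is nonzero and satisfies $[X_i,X_i]=0$. So it extends to a basis $X_i,f_i,f'_i$ of $W_i$ in whose coordinates the quadratic form is $\pm(\zeta_1^2-\zeta_0\zeta_2)$. Since $(W_i,X_i)$ converges to $(E_0^\perp,X_0)$, we can choose these bases to converge to such a basis of $E_0^\perp$.

For $X\in A_i\cap C_i$, write
$$X=P+\zeta_0X_i+\zeta_1f_i+\zeta_2f'_i,\qquad P\in U_i.$$
Then $\zeta_0=1+O(\rho_i)$ and $\zeta_1=O(\rho_i)$. The projection $\Pi_{X_i}$ is injective on $U_i$ with a uniformly bounded inverse, so Lemma 10 gives $\|P\|=o(\rho_i)$. Since $[X,X]=0$,
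$$|\zeta_1^2-\zeta_0\zeta_2|=|[P,P]|=o(\rho_i^2).$$
Hence $\zeta_2=\zeta_1^2+o(\rho_i^2)$. Set $\xi_i=(\zeta_0,\zeta_1/\rho_i,\zeta_2/\rho_i^2)$ and $a_i=\zeta_1/\rho_i$. Then (C2) holds with $k=3$.

For two vertices of $A_i\cap C_i$, we have
$$X-X'=(\zeta_0-\zeta'_0)X_i+(\zeta_1-\zeta'_1)f_i+o(\rho_i).$$
Applying $\ell$ gives $|\zeta_0-\zeta'_0|=O(|\zeta_1-\zeta'_1|)+o(\rho_i)$, and (C3) follows. So $X_0$ is a curve point, contradicting Lemma 11.

*The case (T′).* Suppose that $E_X$ projects onto the first factor $\mathbb R^k$ for a set of red vertices of positive measure. Choose a typical $X_0$ in this set. The claim applies to the projection onto the second factor, contradicting Lemma 11.

Otherwise, for almost every $X$, some nonzero polynomial vanishes at all values $\beta$ in its fiber. Some value $\beta_0$ therefore has positive mass. The vectors of $E_X$ whose first component is a multiple of $\mathsf m_k(\beta_0)$ form a subspace of positive mass. By regularity, this subspace is $E_X$. Thus $\beta$ is almost surely a function of $X$.

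This property survives restriction. Exchanging the colors and repeating the argument, we may also assume that $\alpha$ is a function of $Y$. Now the triple
$$\bigl(\alpha,\beta,P\cdot\mathsf m_k(\beta)\bigr)=\bigl(\alpha,\beta,-Q\cdot\mathsf m_k(\alpha)\bigr)$$
is almost surely determined by $X$ alone, and also by $Y$ alone. Label each vertex by the cell that contains its triple in a grid of side $\rho$. Equal labels define an $O(\rho)$-clustering of mass one, contradicting wildness. ∎

### 4.5 Proof of the Clustering Lemma

*Proof of Lemma 5.* Normalize $\Delta=1$, and suppose that no $\tau$ works. Take a counterexample $(S_i,\mu_i)$ for $\tau=1/i$, and a model $S'_i$ within $1/i$ of $S_i$. Its entries are at most $2$ in absolute value. After passing to a subsequence, all the models have the same type, where a model of rank at most five is counted as type (L). We first write $S'_i(r,b)=\langle X_r,Y_b\rangle$ with uniformly bounded vectors.

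*Types (L) and (Q).* Among the row vectors, choose a basis of their span with maximum volume, and use it as the coordinate basis. By Cramer's rule, all coordinates of the $X_r$ are at most $1$ in absolute value. The dual coordinates of the $Y_b$ are entries of $S'_i$. In type (L), we pad the vectors to dimension five. In type (Q), they satisfy $X_r^{\mathsf T}G_iX_r=Y_b^{\mathsf T}G_i^{-1}Y_b=0$ for some Lie form $G_i$.

*Type (T).* Choose $k$ rows $r_j$ whose values $\alpha_{r_j}$ have the largest absolute Vandermonde determinant. If there are fewer than $k$ distinct values, choose one row for each value. Replace every $Q_b$ by its interpolant at these values, which does not change the matrix. The Lagrange polynomials $L_j$ satisfy $|L_j(\alpha_r)|\le1$ for all $r$. So all the $\alpha_r$ lie in $O(k^2)$ compact intervals on which every $|L_j|$ is at most $1$.

Let $H(\alpha,\beta)=\sum_jL_j(\alpha)P_{r_j}(\beta)$. Subtract $H(\alpha_r,\cdot)$ from $P_r$, and add $H(\cdot,\beta_b)$ to $Q_b$. The matrix is unchanged, and now $Q_b(\alpha_{r_j})=S'_i(r_j,b)$. Hence $|Q_b|\le2k$ on the intervals, and $|P_r(\beta_b)|\le2k+2$ for all $r$ and $b$. The same interpolation in $\beta$ gives $O(k^2)$ intervals on which all the $P_r$ are $O(k^2)$.

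Restrict the matrix and $\mu_i$ to a pair of intervals of mass $\Omega(k^{-4})$, and parametrize each interval affinely by $[0,1]$. All coefficients are now bounded, and the vectors have the form in (T′).

*The limit is tame.* View $\mu_i$ as a measure on pairs of vectors, and pass to a weakly convergent subsequence. Every point in the support of the limit $\mu$ is a limit of points in the supports of the $\mu_i$. So $\mu$ is a contact measure. In types (L) and (T), it is tame by Lemma 12.

In type (Q), we may assume that $G_i/\|G_i\|\to G$ and $G_i^{-1}/\|G_i^{-1}\|\to G'$. These limits are nonzero symmetric matrices. They satisfy $X^{\mathsf T}GX=Y^{\mathsf T}G'Y=0$ on the support, and $GG'=\kappa I$ for some $\kappa\ge0$. If $\kappa>0$, we are in case (Q′). Suppose that $\kappa=0$, so the ranks of $G$ and $G'$ sum to at most six.

If $X$ lies in some hyperplane with positive probability, we restrict to this event and project $Y$ onto the hyperplane. This gives case (L′), and the same applies with the colors exchanged. In particular, this covers the possibility that $G$ or $G'$ is semidefinite or has rank at most two.

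Otherwise, both matrices are indefinite of rank three, and $V$ is the orthogonal sum of their ranges. In suitable coordinates, the component of $X$ in the range of $G$ satisfies $\zeta_1^2=\zeta_0\zeta_2$, with $\zeta_0\ne0$ almost surely. Restrict to a set on which $\zeta_0$ has a fixed sign and is bounded away from zero. After rescaling $X$, and negating the coordinates if necessary, this component is $\mathsf m_3(\alpha)$. Treat the component of $Y$ in the range of $G'$ in the same way, and use dual coordinates for the two remaining components. This gives case (T′). So $\mu$ is tame in all cases.

*Returning to the matrices.* Take a $\rho$-clustering of $\mu$ with mass at least $\rho^{\gamma/2}$, where $\rho$ is small. Shrink its sets to compact sets that retain half of the mass. Then enlarge them to open sets, pairwise disjoint within each color, such that the entries in each block are less than $2\rho$. By weak convergence, for large $i$ these sets define a $3\rho$-clustering of $S_i$ with mass $\Omega(k^{-4}\rho^{\gamma/2})$. For small $\rho$, this mass is at least $(3\rho)^\gamma$, and $1/i\le3\rho\le1/2$ for large $i$. This contradicts the choice of $(S_i,\mu_i)$. ∎

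## 5 Computing the Covers

In this section, we prove Lemma 4. We first turn the Clustering Lemma into an algorithm, and then apply it to each admissible cost.

### 5.1 Hierarchical Refinement

A nonnegative matrix is *$(k,\tau)$-structured above $t$* if every submatrix whose largest entry is some $\Delta\ge t$ is entrywise within $\tau\Delta$ of a $k$-model. A nonnegative $k$-model has this property for all $\tau$ and $t$.

**Lemma 13.** *For all constants $k$, $D$, and $\gamma>0$, there are constants $\tau$ and $K$ with the following property. Let $S$ have $n$ rows and columns in total, have entries at most $\Delta$, and be $(k,\tau)$-structured above $t$, where $0<t\le\Delta$. Suppose that we are given vectors $X_r,Y_b\in\mathbb Q^D$ such that $\hat S(r,b)=\langle X_r,Y_b\rangle$ is within $t$ of $S(r,b)$. Then we can compute a $(t,K)$-cover of $S$ with $O(n(\Delta/t)^\gamma)$ arithmetic operations.*

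*Proof.* Put $\gamma'=\gamma/4$, and take $\tau$ from Lemma 5 for $k$ and $\gamma'$.

We first iterate that lemma. Let $t\le t'\le\Delta'$, and consider a submatrix with entries at most $\Delta'$ and a distribution on its entries of value at most $t'$. We claim that some $(t'/\tau)$-clustering has mass at least $(t'/\Delta')^{\gamma'}$. If all entries are at most $t'/\tau$, the whole submatrix is such a clustering. Otherwise, we may assume that $\Delta'$ is the largest entry, and Lemma 5 gives a $\rho\Delta'$-clustering of mass at least $\rho^{\gamma'}$ with $t'\le\rho\Delta'\le\Delta'/2$. Applying induction inside each of its blocks proves the claim.

Now fix a sufficiently small constant $\rho$. We describe one refinement step for a block with entries at most $\Delta$, where $\rho\Delta\ge t$.

Choose a basis among its row vectors by repeatedly taking the vector farthest from the span of those already chosen. Every row vector then has coefficients at most $2^D$ in absolute value. (This is an approximate barycentric spanner in the sense of [3].) Group the rows by rounding their coefficients down to multiples of $\rho/(2D)$. Since $|\hat S|\le2\Delta$ on the block, two rows in the same group differ by at most $\rho\Delta$ in $\hat S$. Group the columns in the same way, and pick a representative of each group. The representatives form a submatrix with $\rho^{-O(D)}$ entries.

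Mark the entries of this submatrix with $\hat S\le4\rho\Delta$. Their values in $S$ are at most $5\rho\Delta$. Apply the claim repeatedly, with $t'=5\rho\Delta$, to the uniform distribution on the marked entries that are not yet covered. It follows that all marked entries can be covered by
$$O\bigl(\rho^{-\gamma'}\log(1/\rho)\bigr)\le\rho^{-2\gamma'}$$
clusterings whose blocks satisfy $\hat S\le6\rho\Delta/\tau$. Since the submatrix has constant size, we find such a family by exhaustive search in constant time.

Replace each representative by its group, and discard empty blocks. An entry with $S\le t$ has a marked representative, so it is covered. Every entry of a new block has $S\le9\rho\Delta/\tau\le\sqrt\rho\,\Delta$. Each row and each column occurs in at most $\rho^{-2\gamma'}$ new blocks, and the step takes linear time.

We refine recursively until the bound on the entries is less than $t/\rho$, and set $K=1/\rho$. There are at most $2\log_{1/\rho}(\Delta/t)$ levels. So the total size and time are $O(n(\Delta/t)^{4\gamma'})$. ∎

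### 5.2 Slack Matrices in the Plane

**Lemma 14.** *Fix $q\ne1$ and $k\ge2$. Suppose that the red and blue points lie in two squares of sufficiently small side $h$ in the plane, and that all distances between the two squares are in $[1/2,3]$. If all slacks are in $[0,\Delta]$, then the slack matrix is within $O(\sqrt h\,\Delta+h^k)$ of a $k$-model.*

*Proof.* Write $\phi(r,b)=\|r-b\|^q$. Near the two squares, its derivatives of each fixed order are bounded. Its mixed Hessian has singular values $q\|r-b\|^{q-2}$ and $q|q-1|\,\|r-b\|^{q-2}$, which are $\Theta(1)$. Let $D_R$ and $D_B$ be the diameters of the red and blue sets, attained by $r_0,r_1$ and by $b_0,b_1$. Let $H$ be the mixed Hessian at $(r_0,b_0)$.

Suppose first that $D_RD_B\le\Delta/\sqrt h$. We have
$$\phi(r,b)=\phi(r,b_0)+\phi(r_0,b)-\phi(r_0,b_0)+(r-r_0)^{\mathsf T}H(b-b_0)+O(hD_RD_B).$$
So the slack matrix is within $O(\sqrt h\,\Delta)$ of a matrix of rank at most four.

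Suppose now that $D_RD_B>\Delta/\sqrt h$. Define $f(x)=(\phi(x,b_1)-\phi(x,b_0))/D_B$. Its derivatives of each fixed order are bounded, and its gradient at $r_0$ has norm $\Theta(1)$. The dual values cancel in the alternating sum of the four slacks on $\{r,r_0\}\times\{b_0,b_1\}$. Hence every red point satisfies $|f(r)-f(r_0)|\le2\Delta/D_B$.

By the implicit function theorem, the level curve of $f$ through $r_0$ has a parametrization $\Gamma$, as a graph over its tangent line, with bounded derivatives up to order $k$. Every red point $r$ is within $O(\Delta/D_B)$ of a point $\hat r=\Gamma(\alpha_r)$ with $|\alpha_r|=O(h)$. In the same way, every blue point $b$ is within $O(\Delta/D_R)$ of a point $\hat b=\Gamma'(\beta_b)$ on another such curve. Since the mixed Hessian is bounded,
$$\phi(r,b)=\phi(r,\hat b)+\bigl(\phi(\hat r,b)-\phi(\hat r,\hat b)\bigr)+O\Bigl(\frac{\Delta^2}{D_RD_B}\Bigr).$$
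The error is $O(\sqrt h\,\Delta)$. For fixed $r$, the first term is a smooth function of $\beta_b$. For fixed $b$, the term in parentheses is a smooth function of $\alpha_r$. Replace both by their Taylor polynomials of degree $k-1$, and absorb $y_r$ and $y_b$ in the constant terms. This gives a model of type (T) with an additional error of $O(h^k)$. ∎

### 5.3 Proof of the Cover Lemma

*Proof of Lemma 4.* We may assume that $N$ exceeds any given constant, since otherwise the instance has constant size. In every use of Lemma 13 below, $\Delta/t$ is at most a power of $N$ that depends only on $q$. We choose the exponent in that lemma so that its running time is $O(N^{\gamma/2})$ per row and column.

*Squared Euclidean cost, $d\le3$.* The slack is $(\|r\|^2-y_r)+(\|b\|^2-y_b)-2\,r\cdot b$. It has rank at most five, so Lemma 13 applies directly.

*Euclidean cost, $d\le3$.* We may take $d=3$. Lift a red point to $x_r=(r,y_r)\in\mathbb R^4$ and a blue point to $x_b=(b,-y_b)$. For each of the $O(\log N)$ scales $L=t,2t,4t,\dots$, place the lifted points in a grid of side $L$.

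Consider a pair with slack at most $t$, and let $L$ be the least scale with $\|r-b\|\le100L$. Note that $\|r-b\|-t\le y_r+y_b\le\|r-b\|$. If $L=t$, the two lifted points are within distance $O(t)$. We cover all such pairs by the blocks formed by pairs of nearby cells, in which all slacks are $O(t)$.

If $L>t$, then $\|r-b\|>50L$. Throughout the two cells that contain the pair, both the spatial distance and the difference of the last coordinates lie in $[40L,110L]$. We treat every pair of cells with this property separately. Each cell belongs to $O(1)$ such pairs. On such a pair, the matrix
$$S(r,b)=\|r-b\|^2-(y_r+y_b)^2=s(r,b)\bigl(\|r-b\|+y_r+y_b\bigr)$$
satisfies $80L\,s\le S\le220L\,s$.

Let $x\circ x'=x_1x'_1+x_2x'_2+x_3x'_3-x_4x'_4$. Map $x\in\mathbb R^4$ to $(x,\,x\circ x,\,1)\in\mathbb R^6$, and define
$$\bigl[(x,u,v),(x',u',v')\bigr]=uv'+vu'-2\,x\circ x'.$$
This is a Lie form. Its value on the images of $x$ and $x'$ is $(x-x')\circ(x-x')$. This equals zero for $x=x'$, and it equals $S(r,b)$ for $x=x_r$ and $x'=x_b$. So $S$ is a nonnegative model of type (Q). Lemma 13 gives a $(220Lt,K)$-cover of $S$, which is a $(t,3K)$-cover of the slacks in the two cells. The total time is $O(nN^{\gamma/2}\log^{O(1)}N)$.

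*The plane, $q\ne1$.* Let $h$ be the largest power of two that is at most $N^{-\gamma/8}$. Choose a constant $k$ with $h^{k-1}\le(2N)^{-q}$. For each power of two $L$ between $1$ and $2N$, use a grid of side $hL$. Take every pair of cells all of whose mutual distances are in $[L/2,3L]$. These pairs cover $R\times B$, and each point occurs in $O(h^{-2}\log N)$ of them.

In one pair of cells, divide lengths by $L$ and costs by $L^q$. The threshold becomes $t_0=t/L^q\ge h^{k-1}$. Lemma 14 applies to every submatrix, so the slack matrix is $(k,O(\sqrt h))$-structured above $t_0$. For large $N$, it is therefore $(k,\tau)$-structured.

The Taylor polynomial of the cost of degree $k-1$, with coefficients rounded to $O(\log N)$ bits, gives vectors of constant dimension that represent the slacks within $t_0$. Lemma 13 now applies. The total time is $O(nh^{-2}N^{\gamma/2}\log^{O(1)}N)=O(nN^\gamma)$. ∎

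## 6 Reduction to Bounded Spread

As in [19], we first estimate the optimum within a polynomial factor and then round. In fixed dimension, sorting is enough for the estimate.

*Proof of Lemma 3.* For $t\ge0$, sort the points along each coordinate, and cut each sorted list at the gaps longer than $t$. A *$t$-cell* is a maximal set of points that are not separated in any coordinate. Points in different $t$-cells are more than $t$ apart. Since $d\le3$, each $t$-cell has diameter at most $2nt$.

Call a point *heavy* if its penalty exceeds $t^q$. Call $t$ *sufficient* if every $t$-cell has a matching that covers its heavy points. Equivalently, in each cell, the number of heavy points of either color is at most the number of points of the other color. This property is monotone in $t$. It changes only at a gap length or at a value $p(v)^{1/q}$. So binary search finds the least sufficient $t$ in $O(n\log^2n)$ time.

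An optimal matching shows that $\mathsf{OPT}^{1/q}$ is sufficient. The matchings inside the $t$-cells give an upper bound. Hence
$$t^q\le\mathsf{OPT}\le n(2nt)^q.$$
If $t=0$, these matchings are optimal. Otherwise, rescale so that $t=1$, and put $W=n(2n)^q$.

Cap all penalties at $4W$. In each coordinate, shorten every gap longer than $(4W)^{1/q}$ to that length. Costs only decrease, and every pair cost or penalty that changes remains at least $4W$. So the optimum and the set of $(1+\varepsilon)$-approximate matchings are unchanged. After a translation, all coordinates are nonnegative and at most $n^{O(1)}$.

Multiply lengths by $\Lambda$ and penalties by $\Lambda^q$. Round the red coordinates to even integers, the blue coordinates to odd integers, and the penalties to integers. The cost of any matching changes by at most $n^{O(1)}(1+\Lambda^{q-1})$. Choose $\Lambda=(K'n/\varepsilon)^{O(1)}$ so that both this error and $K'n$ are at most $\varepsilon\Lambda^q/3$. The scaled optimum is at least $\Lambda^q$, so the lemma follows. ∎

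## 7 Hardness of the Remaining Cases

We show that every other cost contains the squared point-line incidence matrix in its fourth-order Taylor expansion. The coefficient $\kappa_0$ below is positive, which corresponds to a failure of the Ma–Trudinger–Wang condition [18] in the nondegenerate cases. The proof does not use that theory.

*Proof of Theorem 2.* After a shear, we may assume that no input line is vertical.

*From an incidence to a perfect matching.* Choose a point $o$ that lies on no input line and whose first coordinate differs from those of all input points. Choose a nonvertical line $\ell_0$ that is parallel to no input line and contains neither $o$ nor an input point. Sufficiently large, polynomially bounded integers give such a choice.

Add $o$ and $\ell_0$ to the instance. For each input point $x$, add the line $ox$. For each input line $\ell$, add the point $\ell\cap\ell_0$. There are now $2n+1$ points and $2n+1$ lines, counted with multiplicity.

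We claim that the new incidence graph has a perfect matching if and only if the input has an incidence. If $x\in\ell$, match $x$ to $\ell$, match $\ell\cap\ell_0$ to $\ell_0$, and match $o$ to $ox$. Match every other input point and input line to the object added for it. Conversely, if the input has no incidence, then $o$ and the $n$ input points are incident only to the $n$ lines $ox$. So no perfect matching exists.

Write a point as $(a,u)$ and a line as $\{(x,\,a'x-u'):x\in\mathbb R\}$. They are incident exactly when $F=aa'-u-u'$ is zero. All parameters are rationals whose numerators and denominators are at most some $W=n^{O(1)}$. Thus $F\ne0$ implies $|F|\ge W^{-4}$.

*The embedding.* It suffices to treat the four cases in the following table, since extra coordinates can be set to zero. A red point will depend on parameters $a,c,g$, and a blue point on $a',c',g'$. The table gives their difference $z=r-b$. In each row, $z$ is the sum of a function of the red parameters and a function of the blue parameters, which defines $r$ and $-b$. Here $\lambda>0$ is small, $A=a^2+a'^2$, and $\chi=\frac{q-2}{2(q-1)}$.

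| Case | $z$ | $(\kappa_0,\kappa_1,\kappa_2)$ |
|---|---|---|
| $d=3$, $q>2$ | $\bigl(1+\lambda^2(c+c'-\chi A),\ \lambda a+\lambda^3g',\ \lambda a'+\lambda^3g\bigr)$ | $\bigl(\frac{q-2}{4(q-1)},\,q-1,\,1\bigr)$ |
| $d=3$, $q<2$, $q\ne1$ | $\bigl(1+\lambda a-\lambda^2\chi a'^2+\lambda^3g',\ \lambda a'+\lambda^3g,\ \lambda^2(c+c')\bigr)$ | $\bigl(\frac{2-q}4,\,1,\,q-1\bigr)$ |
| $d=4$, $q=1$ | $\bigl(1-\lambda^2a^2,\ \lambda a+\lambda^3g',\ \lambda a'+\lambda^3g,\ \lambda^2(c+c')\bigr)$ | $\bigl(\frac14,\,1,\,1\bigr)$ |
| $d=4$, $q=2$ | $\bigl(1+\lambda^2A,\ \lambda a+\lambda^3g',\ \lambda a'+\lambda^3g,\ \lambda^2(c+c')\bigr)$ | $(1,1,1)$ |

We claim that, up to terms that depend on only one of the two points,
$$\|z\|^q=q\lambda^4\bigl(\kappa_0a^2a'^2+\kappa_1cc'+\kappa_2ag'+a'g\bigr)+O\bigl(\lambda^5W^{O(1)}\bigr).\tag{2}$$
To check this, write $z=(z_1,z_\perp)$ and use
$$\|z\|^q=z_1^q+\tfrac q2z_1^{q-2}\|z_\perp\|^2+\tfrac{q(q-2)}8z_1^{q-4}\|z_\perp\|^4+O(\|z_\perp\|^6).$$

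In the first, third, and fourth rows, write $z_1=1+\lambda^2\sigma$. Write the fourth coordinate as $\lambda^2\sigma'$, where $\sigma'=0$ in the first row. There are no mixed terms below order four, and the coefficient of $q\lambda^4$ is
$$\tfrac{q-1}2\sigma^2+\tfrac{q-2}2\sigma A+\tfrac{q-2}8A^2+\tfrac12\sigma'^2+ag'+a'g.$$
Substitution gives the listed constants.

In the second row, the only mixed term of order three is $q\lambda^3aa'^2\bigl(\frac{q-2}2-(q-1)\chi\bigr)$, which is zero. The mixed part of the coefficient of $q\lambda^4$ is
$$\Bigl(\tfrac{(q-2)(q-3)}4-\tfrac{(q-1)(q-2)}2\chi\Bigr)a^2a'^2+cc'+(q-1)ag'+a'g,$$
and the first coefficient equals $(2-q)/4$. This proves (2).

In every row, $\kappa_0>0$ and $\kappa_1,\kappa_2\ne0$. Set
$$c=\frac{2\kappa_0u}{\kappa_1},\qquad g=-2\kappa_0au,\qquad c'=u',\qquad g'=-\frac{2\kappa_0a'u'}{\kappa_2}.$$
The expression in parentheses in (2) becomes $\kappa_0(F^2-u^2-u'^2)$. Hence every perfect matching $M$ has cost
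$$\mathrm w_0+q\kappa_0\lambda^4\sum_{M}F^2+O\bigl(n\lambda^5W^{O(1)}\bigr),$$
where $\mathrm w_0$ does not depend on $M$.

Choose $\lambda=n^{-O(1)}$ so that the error term is less than $q\kappa_0\lambda^4W^{-8}/4$. Every perfect matching has cost $O(n)$. So, for a suitable $\varepsilon=n^{-O(1)}$, a $(1+\varepsilon)$-approximate perfect matching consists only of incident pairs whenever such a matching exists. Checking the returned pairs decides Hopcroft's problem. ∎

## References

1. P. K. Agarwal, H.-C. Chang, S. Raghvendra, and A. Xiao. Deterministic, near-linear ε-approximation algorithm for geometric bipartite matching. *STOC*, 2022.
2. P. K. Agarwal, A. Efrat, and M. Sharir. Vertical decomposition of shallow levels in 3-dimensional arrangements and its applications. *SIAM J. Comput.*, 1999.
3. B. Awerbuch and R. Kleinberg. Online linear optimization and adaptive routing. *J. Comput. Syst. Sci.*, 2008.
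4. J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, and A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. *FOCS*, 2023.
5. S. Cabello, S.-W. Cheng, O. Cheong, and C. Knauer. Geometric matching and bottleneck problems. *SoCG*, 2024.
6. T. E. Cecil. *Lie Sphere Geometry*. Springer, second edition, 2008.
7. T. M. Chan and D. W. Zheng. Hopcroft's problem, log\* shaving, 2D fractional cascading, and decision trees. *SODA*, 2022.
8. L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, and S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. *FOCS*, 2022.
9. H. Edelsbrunner and M. Sharir. A hyperplane incidence problem with applications to counting distances. *SIGAL International Symposium on Algorithms*, 1990.
10. J. Erickson. On the relative complexities of some geometric problems. *CCCG*, 1995.
11. J. Erickson. New lower bounds for Hopcroft's problem. *Discrete Comput. Geom.*, 1996.
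12. E. Fox and J. Lu. A deterministic near-linear time approximation scheme for geometric transportation. *FOCS*, 2023.
13. T. Feder and R. Motwani. Clique partitions, graph compression and speeding-up algorithms. *J. Comput. Syst. Sci.*, 1995.
14. H. N. Gabow and R. E. Tarjan. Faster scaling algorithms for network problems. *SIAM J. Comput.*, 1989.
15. B. Haeupler, Y. Jiang, and T. Saranurak. Combinatorial minimum cost flow in almost-linear time on dense graphs. arXiv:2610.32556, 2026.
16. M. Hochman and P. Shmerkin. Local entropy averages and projections of fractal measures. *Ann. of Math.*, 2012.
17. N. Lahn and S. Raghvendra. An $\tilde O(n^{5/4})$ time ε-approximation algorithm for RMS matching in a plane. *SODA*, 2021.
18. X.-N. Ma, N. S. Trudinger, and X.-J. Wang. Regularity of potential functions of the optimal transportation problem. *Arch. Ration. Mech. Anal.*, 2005.
19. E. Oh, S. Park, and C. Song. Approximation algorithm for the min-cost bipartite matching with penalties. arXiv, September 2026.
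20. S. Park and E. Oh. Exact subquadratic algorithm for many-to-many matching on planar point sets with integer coordinates. arXiv:2604.16921, 2026.
21. S. Raghvendra and P. K. Agarwal. A near-linear time ε-approximation algorithm for geometric bipartite matching. *J. ACM*, 2020.
22. D. Rohatgi. Conditional hardness of earth mover distance. *APPROX*, 2019.
23. R. Sharathkumar. A sub-quadratic algorithm for bipartite matching of planar points with bounded integer coordinates. *SoCG*, 2013.
24. R. Sharathkumar and P. K. Agarwal. Algorithms for the transportation problem in geometric settings. *SODA*, 2012.
25. P. M. Vaidya. Geometry helps in matching. *SIAM J. Comput.*, 1989.

*Notes on the references.* In Section 1, the citation [12] for biclique compression refers to Feder and Motwani (item 13), and the citation [13] for approximation schemes refers to Fox and Lu (item 12). The choice of scale in Lemma 8 uses the local entropy averaging idea of [16].
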